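\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{property}[thm]{Condition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\let\le\leqslant
\let\ge\geqslant
\let\opn\operatorname
\let\mf\mathfrak
\let\sm\smallsetminus
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\T{\mathbb T}
\newcommand\Gm{\mathbb G_{\mathrm m}}
\newcommand\Hy{\mathbb H}
\newcommand\Ho{\mathcal H}
\newcommand\SH{\mathcal{SH}}
\newcommand\cO{\mathcal O}
\newcommand\tG{\widetilde G}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Spin{Spin}
\DeclareMathOperator\Th{Th}
\DeclareMathOperator\Fr{Fr}

\title[Nilpotent structure of $K_1$ over an arbitrary ring]
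{The nilpotent structure of $K_1$ of classical groups over an arbitrary commutative ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bak proved that the group $\GL_n(R)/\opn E_n(R)$, $n\ge3$, is nilpotent-by-abelian if the
commutative ring $R$ has finite dimension. We prove this for every commutative ring, with a
bound on the nilpotency class that depends only on $n$. The same holds for the split
symplectic, orthogonal and spinor groups, for the group of type $G_2$, and for the quotients
$C(R,\mf a)/E(R,\mf a)$ that occur in the normal structure theorem. In particular,
$\opn E_n(R)$ is a fixed term of the derived series of $\GL_n(R)$. The proof uses generic
elements to turn the question into one about the $\A^1$-homotopy type of the group scheme
over $\Z$, which is then solved in the stable motivic category.
\end{abstract}

\maketitle

\section*{Introduction}

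This article removes the dimension assumption from the theorem on the nilpotent structure of
nonstable $K_1$ for the split classical groups and for $G_2$.
Let $G$ be a split reductive group scheme over $\Z$ whose root system is irreducible of rank
at least 2, and let $R$ be a commutative ring. By theorems of Suslin and Taddei~\cite{Suslin,Taddei}
the elementary subgroup $E(R)$ is normal in $G(R)$. Put $K_1^G(R)=G(R)/E(R)$.

\begin{defn}
The functor $K_1^G$ is \emph{uniformly nilpotent-by-abelian} if there is an integer $c$ such that,
for every commutative ring $R$, the commutator subgroup of $K_1^G(R)$ is nilpotent of class at most $c$.
\end{defn}

Our main result, Theorem~\ref{main}, says that this property holds for
$$
\GL_n,\ \SL_n\ (n\ge3),\qquad \Sp_{2m}\ (m\ge2),\qquad \SO_n,\ \Spin_n\ (n\ge5),\qquad G_2.
$$
Nothing is assumed about $R$; in particular, 2 and 3 need not be invertible.

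The question comes from the description of normal subgroups. The normal structure theorem,
see~\cite{Vaserstein,StepNew}, places a subgroup normalized by $E(R)$ between a relative elementary
group $E(R,\mf a)$ and a full congruence subgroup $C(R,\mf a)$. It does not describe the quotient of these
two groups, which for $\mf a=R$ is $K_1^G(R)$. Van der Kallen~\cite{vdK} showed that this quotient can be
nonabelian. Bak~\cite{Bak} proved that for $\GL_n$ it is nilpotent-by-abelian if $R$ has finite
Bass--Serre dimension. His theorem was extended to unitary groups in~\cite{Hazrat}, to Chevalley groups
in~\cite{HV}, and to the relative case in~\cite{BHV}; see also~\cite{StepUniloc}, and~\cite{Voronetsky} for
recent work on locally isotropic groups. The bounds given by Bak's method grow with the dimension. As far as we know,
even the solvability of $\GL_n(R)/\opn E_n(R)$ for an arbitrary commutative ring was unknown.

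We obtain a bound independent of $R$ and $\mf a$ for all the quotients $C(R,\mf a)/E(R,\mf a)$.
It also follows that all values in $G(R)$ of a fixed derived word are products of a bounded number
of elementary root unipotents. The bounded length theorem of Stepanov~\cite{StepUniloc} concerns commutators
in which one argument is elementary, whereas here all arguments are arbitrary.
The passage to the commutator subgroup is necessary: a theorem of Rao~\cite{Rao} implies that
$\SL_n(R)/\opn E_n(R)$ itself need not be nilpotent.

The proof starts from the generic element method of~\cite{StepUniloc,StepNew}. A law in $k$ variables
holds in all the groups $K_1^G(R)$ as soon as it holds for the generic elements over the ring $\Z[G^k]$.
Bak's theorem does not give the law we need, because the dimension of this ring exceeds the weight of
the commutator. We use instead that the ring is smooth over $\Z$. By results of Stavrova~\cite{Stavrova}
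and of Asok, Hoyois and Wendt~\cite{AHW1,AHW2}, it is then enough to show that the word map $G^k\to G$ is
trivial in the $\A^1$-homotopy category.

Next we show that it suffices to make an iterated commutator trivial in the \emph{stable} category:
a longer commutator is then trivial unstably. This idea is due to Hopkins~\cite{Hopkins}, who used it for
finite $H$-spaces. In our setting the required suspensions are supplied by the Bruhat decomposition.

Hopkins solves the stable problem by the nilpotence theorem of stable homotopy theory. We replace this step
by a geometric argument. The stable automorphisms of a motivic sphere commute, so commutators act on it
trivially. A classical group is a scheme of frames, and we show that it is stably built from finitely many spheres
in a way compatible with left translations. Hence commutators act on it unipotently. Recall that
sphere fibrations also underlie Zabrodsky's theorem~\cite{Zabrodsky} on the homotopy solvability of compact
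classical groups.

We do not compute the constant $c$. For the types $F_4$, $E_6$, $E_7$ and $E_8$ we do not have the
last step of the argument, and we obtain only a weaker statement, Proposition~\ref{Engel}.

\section{Notation}\label{notation}

For elements of a group $\Gamma$ put $[a,b]=a^{-1}b^{-1}ab$ and
$[a_1,\dots,a_k]=[a_1,[a_2,\dots,a_k]]$. We write $\Gamma'$ for the commutator subgroup,
$\Gamma^{(d)}$ for the terms of the derived series, and $\gamma_1(\Gamma)=\Gamma,\gamma_2(\Gamma),\dots$ for
the lower central series. A group is nilpotent of class at most $c$ provided that
$[a_1,\dots,a_{c+1}]=1$ for all $a_i$ from some generating set.
If $I$ is the augmentation ideal of $\Z[\Gamma]$, then $\gamma_r(\Gamma)\subseteq1+I^r$.

Rings are commutative and unital. A smooth scheme is a smooth separated scheme of finite type over $\Z$.
Until the end of Section~\ref{frames} we assume the following.

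\begin{property}\label{list}
$G$ is one of the split group schemes $\GL_n$ $(n\ge3)$, $\Sp_{2m}$ $(m\ge2)$, $\SO_n$ $(n\ge5)$, $G_2$ over $\Z$.
\end{property}

Here $\SO_n$ is the kernel of the determinant for odd $n$ and of the Dickson invariant for even $n$,
see~\cite[Appendix~C]{Conrad}. Let $\tG$ be the simply connected group with the same root system.
The commutator morphism of $\tG$ factors through the square of the adjoint group. Therefore, the commutator
morphism $G\times G\to G$ lifts along $\tG\to G$ to a morphism
$$\kappa:G\times G\to\tG.$$
The projections $g_1,\dots,g_k:G^k\to G$, viewed as elements of $G(\Z[G^k])$, are called the
\emph{generic elements}. Any $k$ elements of $G(R)$ are their images under a ring homomorphism $\Z[G^k]\to R$.

Denote by $\Ho$ and $\Ho_\bullet$ the unpointed and the pointed $\A^1$-homotopy categories over $\Z$~\cite{MV};
their objects are called spaces. Put $\T=\A^1/\Gm\simeq S^1\wedge\Gm$. Let $\SH(S)$ be the stable motivic
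category over a scheme $S$~\cite{Voevodsky}, and $\SH=\SH(\opn{Spec}\Z)$. This is a tensor triangulated
category in which $\T$ is invertible. The functor $\Sigma^\infty:\Ho_\bullet\to\SH$ respects smash
products and takes cofibre sequences to distinguished triangles.
For a vector bundle $N$ let $N^\times$ be the complement of the zero section and $\Th(N)=N/N^\times$.
The trivial line bundle is denoted by $\cO$; thus $\Th(N\oplus\cO)\simeq\T\wedge\Th(N)$.
We use the following facts.

\begin{enumerate}
\item[(H1)] A Zariski locally trivial morphism of smooth schemes whose fibres are affine spaces is an
isomorphism in $\Ho$. We call such a morphism an \emph{affine fibration}.
\item[(H2)] If $Z$ is a smooth closed subscheme of a smooth scheme $Y$ with normal bundle $N$, then
$Y/(Y\sm Z)\simeq\Th(N)$, naturally with respect to isomorphisms of pairs~\cite[\S3, Theorem~2.23]{MV}.
\item[(H3)] Let $f$ be a morphism in $\Ho_\bullet$ whose source is a finite smash product of pointed smooth
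schemes. If $\Sigma^\infty f=0$, then $\T^{\wedge a}\wedge f$ is null in $\Ho_\bullet$ for some
$a$~\cite[Theorem~5.2]{Voevodsky}.
\item[(H4)] For $m\ge1$ the schemes $\A^m\sm0$,
$$
Q_{2m-1}=\Bigl\{\sum_{i=1}^mx_iy_i=1\Bigr\},\qquad Q_{2m}=\Bigl\{\sum_{i=1}^mx_iy_i=z(1-z)\Bigr\}
$$
are \emph{spheres}, i.\,e. are isomorphic in $\Ho$ to spaces of the form $S^p\wedge\Gm^{\wedge q}$.
For $\A^m\sm0$ see~\cite[\S3.2]{MV}; the projection $Q_{2m-1}\to\A^m\sm0$ is an affine fibration;
and $Q_{2m}\simeq\T^{\wedge m}$ over $\Z$ by~\cite{ADF}.
\end{enumerate}

\section{Elementary subgroup and homotopy}

In this section we show that over a smooth $\Z$-algebra the elementary subgroup is detected in $\Ho$.
Comparisons of this kind are due to Asok, Hoyois and Wendt~\cite{AHW2}. We include a proof, since we need
all the groups from Condition~\ref{list} over $\Z$.

\begin{lem}\label{invariance}
Let $R$ be a smooth $\Z$-algebra and let $h\in G(R[t_1,\dots,t_k])$ satisfy $h(0)=1$.
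Then $h\in E(R[t_1,\dots,t_k])$.
\end{lem}

\begin{proof}
Stavrova~\cite{Stavrova} proved that $\tG(R[t])=\tG(R)E(R[t])$ for a simply connected Chevalley group of
rank at least 2, if $R$ is geometrically regular over a Dedekind domain with perfect residue fields.
Induction on $k$ gives the lemma for $\tG$. It remains to lift $h$ to $\tG$; the lift can then be divided by
its value at $0$. For $\GL_n$ we have $\det h=1$, because $R$ is reduced. For $\SO_n$ the obstruction lies in
$H^1_{\mathrm{fppf}}(R[t_1,\dots,t_k],\mu_2)$. As $R$ is regular, the Kummer sequence shows that evaluation
at $0$ is injective on this group. So the obstruction vanishes.
\end{proof}

The next lemma is a form of the patching argument of Vorst~\cite{Vorst}.

\begin{lem}\label{patching}
Let $\varphi:A\to B$ be a ring homomorphism and let $f\in A$ be such that $B=\varphi(A)+fB$.
Then each element of $E(B_f)$ equals $uv$, where $u$ comes from $G(A_f)$ and $v$ comes from $G(B)$.
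\end{lem}

\begin{proof}
It suffices to check that the set of such products is stable under left multiplication by a root unipotent
$x_\alpha(\xi)$, $\xi\in B_f$. The element $u^{-1}x_\alpha(t)u\in G(B_f[t])$ is trivial at $t=0$. Since $G$ is
finitely presented, $u^{-1}x_\alpha(f^lt)u$ comes from $G(B[t])$ for large $l$.
We have $B=\varphi(A)+f^kB$ for all $k$, so $\xi=\varphi(a)+f^lb$ with $a\in A_f$ and $b\in B$. Now
$$
x_\alpha(\xi)uv=\bigl(x_\alpha(\varphi(a))u\bigr)\cdot\bigl(u^{-1}x_\alpha(f^lb)u\cdot v\bigr).\qedhere
$$
\end{proof}

\begin{lem}\label{comparison}
Let $R$ be a smooth $\Z$-algebra and $h\in G(R)$. If the morphism $h:\opn{Spec}R\to G$ is equal in $\Ho$
to the constant morphism $1$, then $h\in E(R)$.
\end{lem}

\begin{proof}
Consider the simplicial group $\mathcal G(R)=G(R[\Delta^\bullet])$, where
$R[\Delta^k]=R[t_0,\dots,t_k]/(\sum t_i-1)$. By Lemma~\ref{invariance}, $\pi_0\mathcal G(R)=G(R)/E(R)$.
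By~\cite[Proposition~2.1.3]{AHW2}, see also~\cite{AHW1}, the map
$\pi_0\mathcal G(R)\to\opn{Hom}_\Ho(\opn{Spec}R,G)$ is bijective provided that $\mathcal G$ satisfies affine
Nisnevich excision. This means the following: if $A\to B$ is an \'etale homomorphism of smooth $\Z$-algebras,
$f\in A$, and $A/fA\cong B/fB$, then $\mathcal G(A)$ is the homotopy fibre product of $\mathcal G(A_f)$
and $\mathcal G(B)$ over $\mathcal G(B_f)$.

This homotopy fibre product is the homotopy fibre over $1$ of the map
$$
\mu:\mathcal G(A_f)\times\mathcal G(B)\to\mathcal G(B_f),\qquad (u,v)\mapsto uv^{-1}.
$$
The actual fibre is $\mathcal G(A)$, because $G$ is a Nisnevich sheaf. So we need only show that $\mu$ is a Kan
fibration. It is an orbit map of a simplicial group, hence a Kan fibration onto its image.
Let $s$ be a simplex of $\mathcal G(B_f)$ having a vertex $uv^{-1}$ in the image. Then $u^{-1}sv$ is trivial
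at this vertex, and so is elementary by Lemma~\ref{invariance}. By Lemma~\ref{patching}, applied to
$A[\Delta^k]\to B[\Delta^k]$, it lies in the image of $\mu$, and hence so does $s$.
Thus the image is a union of connected components, and $\mu$ is a Kan fibration.
\end{proof}

\section{Reduction to the stable category}

We point all group schemes by the identity element. The first lemma says that $\tG$ is divisible by $\T$
up to extensions and retracts.

\begin{lem}\label{Bruhat}
In $\Ho_\bullet$ the scheme $\tG$ is a retract of a space that has a finite filtration, starting from the
base point, with all successive cofibres of the form $\T\wedge D$.
\end{lem}

\begin{proof}
Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups of $\tG$. List the elements
$1=w_0,w_1,\dots,w_s$ of the Weyl group in order of nondecreasing length $\ell$.
The Bruhat cell $Z_i=B^-w_iB$ is closed in the open Gauss cell $w_iU^-B$, and multiplication gives
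an isomorphism
$$
(U\cap w_iU^-w_i^{-1})\times Z_i\cong w_iU^-B,
$$
whose first factor is an affine space of dimension $\ell(w_i)$. The rest of this Gauss cell lies in Bruhat cells of
smaller length; see~\cite[II.1, II.13]{Jantzen}. Hence $\Omega_i=Z_0\cup\dots\cup Z_i$ is open, $Z_i$ is closed in
$\Omega_i$ with trivial normal bundle, and by~(H2)
$$
\Omega_i/\Omega_{i-1}\simeq\T^{\wedge\ell(w_i)}\wedge(Z_i)_+,\qquad \ell(w_i)\ge1\text{ for }i\ge1.
$$
So $\tG/\Omega_0$ has a filtration of the required kind.

Since $\tG$ is simply connected, the points of $T$ over any ring are elementary. Thus the inclusion of
$\Omega_0=U^-TU$ is a product of root unipotents over $\Z[\Omega_0]$. Multiplying their parameters by a variable $t$
we get a homotopy $h(\omega,t)$ from the constant morphism to this inclusion. The homotopy
$h(\omega,t)h(1,t)^{-1}$ has the same ends and is pointed. Therefore, $\Omega_0\to\tG$ is null in $\Ho_\bullet$,
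and the identity of $\tG$ factors through $\tG/\Omega_0$.
\end{proof}

Put $P=G\times G$. The formula
\begin{equation}\label{theta}
\theta_j\bigl((a_1,b_1),\dots,(a_j,b_j),g\bigr)=\bigl[[a_1,b_1],\dots,[a_j,b_j],g\bigr]
\end{equation}
gives $1$ whenever one of the $j+1$ arguments is the base point. So it defines a morphism of pointed presheaves
$\theta_j:P^{\wedge j}\wedge G\to G$, and
\begin{equation}\label{iterate}
\theta_{i+j}=\theta_i\circ(P^{\wedge i}\wedge\theta_j).
\end{equation}
The following lemma is modelled on~\cite{Hopkins}.

\begin{lem}\label{destabilize}
If $\Sigma^\infty\theta_r=0$ for some $r$, then $\tG^{\wedge a}\wedge\theta_j$ is null in $\Ho_\bullet$ for
some $a$ and $j$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the class of pointed spaces $D$ such that $D\wedge\theta_j$ is null for some $j$.
It is closed under retracts and under smash products with arbitrary pointed spaces.
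It is also closed under extensions. Indeed, let $D_1\to D\xrightarrow{p}D_2$ be a cofibre sequence such that
$D_1\wedge\theta_i$ and $D_2\wedge\theta_j$ are null. The restriction of $D\wedge\theta_i$ to
$D_1\wedge P^{\wedge i}\wedge G$ is null, so $D\wedge\theta_i=\psi\circ(p\wedge\opn{id})$ for some
$\psi:D_2\wedge P^{\wedge i}\wedge G\to D\wedge G$. By~\eqref{iterate},
$$
D\wedge\theta_{i+j}=\psi\circ(D_2\wedge P^{\wedge i}\wedge\theta_j)\circ(p\wedge\opn{id}),
$$
and the middle morphism is null.

These closure properties and Lemma~\ref{Bruhat} show that $\T\wedge D\in\mathcal N$ implies
$\tG\wedge D\in\mathcal N$. By~(H3) we have $\T^{\wedge a}\in\mathcal N$ for some $a$. Replacing the factors $\T$ by
$\tG$ one at a time, we obtain $\tG^{\wedge a}\in\mathcal N$.
\end{proof}

\begin{lem}\label{reduction}
If $\Sigma^\infty\theta_r=0$ for some $r$, then $K_1^G$ is uniformly nilpotent-by-abelian.
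\end{lem}

\begin{proof}
Take $a$ and $j$ from Lemma~\ref{destabilize} and put $c=a+j$. Consider the word in the generic elements
$$
w=\bigl[[g_1,g_2],[g_3,g_4],\dots,[g_{2c+1},g_{2c+2}]\bigr]:G^{2c+2}\to G.
$$
It is the composition
$$
G^{2c+2}\to\tG^{\wedge a}\wedge P^{\wedge j}\wedge G
\xrightarrow{\ \tG^{\wedge a}\wedge\theta_j\ }\tG^{\wedge a}\wedge G\to G.
$$
The first arrow applies $\kappa$ to the first $a$ pairs of coordinates, keeps the next $j$ pairs, and takes the
commutator of the last pair. The third arrow sends $(y_1,\dots,y_a,g)$ to $[y_1,\dots,y_a,g]$, where the $y_i$
are mapped to $G$. The middle arrow is null, so $w\in E(\Z[G^{2c+2}])$ by Lemma~\ref{comparison}.
Specializing the generic elements we see that $w$ is a law of $K_1^G(R)$ for every ring $R$.
Commutators generate $K_1^G(R)'$, hence this group is nilpotent of class at most $c$.
\end{proof}

\section{Tame actions}

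From now on a $G$-scheme is a smooth scheme with a left action of $G$. Let $Y$ be a $G$-scheme, $Y_0$ an open
$G$-subscheme, and $X$ a smooth scheme. An element $g\in G(X)$ defines the automorphism
$(x,y)\mapsto(x,g(x)y)$ of $X\times Y$. Thus for $F\in\SH$ the abelian group
$$
F(X;Y,Y_0)=\opn{Hom}_{\SH}\bigl(\Sigma^\infty\bigl((X\times Y)_+/(X\times Y_0)_+\bigr),F\bigr)
$$
is a right $G(X)$-module. We omit $Y_0$ if it is empty. Let $I_X$ be the augmentation ideal of the group ring
of the \emph{commutator subgroup} $G(X)'$.

\begin{defn}
The pair $(Y,Y_0)$ is \emph{tame} if there exists $r$ such that $I_X^r$ annihilates $F(X;Y,Y_0)$ for all $X$ and
$F$. The $G$-scheme $Y$ is tame if $(Y,\varnothing)$ is.
\end{defn}

A scheme with trivial action is tame. So is an open and closed $G$-subscheme of a tame scheme.

\begin{lem}\label{formal}
\begin{enumerate}
\item If two of $Y$, $Y_0$, $(Y,Y_0)$ are tame, then so is the third.
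\item If $Y_1\to Y_2$ is an equivariant affine fibration, then $Y_1$ is tame if and only if $Y_2$ is.
\item The product of two tame $G$-schemes is tame.
\item Let $f$ be an invariant function on $Y$ whose zero scheme $Z$ is smooth of codimension $1$.
If $Y$ and $Y\sm Z$ are tame, then so is $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
The long exact sequence of the pair, which involves the shifts of $F$, consists of $G(X)$-modules.
This gives~(1). Assertion~(2) follows from~(H1).

On $F(X;Y_1\times Y_2)$ the group $G(X)$ has two commuting actions $\rho_1$ and $\rho_2$, one through each factor.
Applying the definition for $Y_1$ with $X\times Y_2$ in place of $X$, we get $\rho_1(I_X)^{r_1}=0$.
Similarly, $\rho_2(I_X)^{r_2}=0$. Since
$$
\rho_1(g)\rho_2(g)-1=(\rho_1(g)-1)\rho_2(g)+(\rho_2(g)-1),
$$
the ideal $I_X^{r_1+r_2}$ acts by zero in the diagonal action. This proves~(3).

In~(4) the pair $(Y,Y\sm Z)$ is tame by~(1). The differential of $f$ trivializes the normal bundle of $X\times Z$
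in $X\times Y$, and $G(X)$ preserves this trivialization. By~(H2) the modules $F(X;Z)$ and
$(\T\wedge F)(X;Y,Y\sm Z)$ are isomorphic.
\end{proof}

The next lemma explains why the commutator subgroup appears in the definition.

\begin{lem}\label{sphere}
Let $Y\to B$ be a morphism of $G$-schemes, the action on $B$ being trivial. Suppose that, if the action is
forgotten, $Y$ is isomorphic over $B$ to $B\times Q$ for a sphere $Q$. Then $Y$ is tame.
In particular, a sphere is tame with respect to any action.
\end{lem}

\begin{proof}
Put $S=X\times B$. The group $G(X)$ acts on $X\times Y$ by automorphisms over $S$. Hence it acts on the
mapping cone of $(X\times Y)_+\to S_+$, and we get a triangle in $\SH(S)$
$$
L[-1]\to\Sigma^\infty(X\times Y)_+\to\mathbf 1_S\to L
$$
with equivariant arrows. The action on the unit object $\mathbf 1_S$ is trivial. The object $L$ is the pullback of
$\Sigma^\infty(S^1\wedge Q)$, so it is invertible. Consequently, the ring
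$\opn{End}(L)\cong\opn{End}(\mathbf 1_S)$ is commutative, and $G(X)'$ acts trivially on $L$.

Let $F_S$ be the pullback of $F$. Since $S$ is smooth,
$F(X;Y)=\opn{Hom}_{\SH(S)}(\Sigma^\infty(X\times Y)_+,F_S)$. This module is the middle term of an exact sequence
whose outer terms are trivial $G(X)'$-modules. So it is annihilated by $I_X^2$.
\end{proof}

We call an equivariant vector bundle $N$ on a $G$-scheme $Y$ a \emph{tame bundle} if, for every equivariant
morphism $Y_1\to Y$ from a tame scheme, the scheme $N_1^\times$ is tame, where $N_1$ is the pullback of $N$.
Pullbacks of tame bundles are tame. The action of $G$ on the fibre of $\cO$ is always trivial.

\begin{lem}\label{bundles}
If $V$ is a representation of $G$ on a nonzero free $\Z$-module of finite rank, then $Y\times V$ is a tame
bundle on $Y$. A bundle $N$ is tame if and only if $N\oplus\cO$ is.
\end{lem}

\begin{proof}
The scheme $V^\times$ is a sphere, so the first assertion follows from Lemmas~\ref{sphere} and~\ref{formal}(3).
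If $Y_1$ is tame, then by Lemma~\ref{formal}(1),(2) the scheme $N_1^\times$ is tame exactly when the pair
$(N_1,N_1^\times)$ is. Adding $\cO$ multiplies the Thom space by $\T$. This does not affect tameness,
because $F$ is arbitrary and $\T$ is invertible.
\end{proof}

\section{Schemes of frames}\label{frames}

Now we prove that $G$ is tame with respect to left translations. We construct a basis of the natural module
step by step and check that tameness is preserved at each step.

For a vector bundle $N$ let $\Fr_k(N)$ be the scheme of tuples consisting of $k$ vectors $e_i$ and $k$ linear
forms $\varphi_i$ in one fibre of $N$ such that $\varphi_i(e_j)=\delta_{ij}$.

\begin{lem}\label{linear}
If $N$ is a tame bundle of rank $n$ on a tame scheme, then $\Fr_k(N)$ is tame for all $k\le n$.
\end{lem}

\begin{proof}
The scheme $\Fr_0(N)$ is the base. Suppose that $\Fr_k(N)$ is tame and $k<n$. The pullback of $N$ to this scheme splits
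equivariantly as $\cO^k\oplus N_k$, where $N_k=\bigcap\ker\varphi_i$. By Lemma~\ref{bundles} the scheme
$N_k^\times$ is tame. The morphism $\Fr_{k+1}(N)\to N_k^\times$ that forgets $\varphi_{k+1}$ is an equivariant
affine fibration.
\end{proof}

For the orthogonal groups nonzero vectors must be replaced by isotropic ones. Let $(N,q)$ be a quadratic bundle
of rank at least 2. We assume that it is nondegenerate, in the sense that on geometric fibres the radical of the polar
form $b$ contains no nonzero isotropic vectors. Then
$$
J(N)=\{v\in N^\times\mid q(v)=0\}
$$
is smooth over the base. Denote by $\Hy$ the hyperbolic plane.

\begin{lem}\label{cone}
Let $V$ be the natural module of $G=\SO_n$. Then $J(V)$ is tame.
\end{lem}

\begin{proof}
First let $W$ be the split quadratic module with $q=\sum_{i=1}^mx_iy_i$, equipped with any action of $G$ by
isometries. Dividing the coordinates $x_i$ by $q$ identifies the morphism $q:\{q\ne0\}\to\Gm$ with the projection
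$\Gm\times Q_{2m-1}\to\Gm$. By Lemma~\ref{sphere} both $\{q\ne0\}$ and $W^\times$ are tame. Hence $J(W)$ is
tame by Lemma~\ref{formal}(4). This settles the case of even $n$.

If $n=2m+1$, take $W$ with $q=\sum_{i=1}^mx_iy_i+zz'$, and put $f=z-z'$. Then $V=\ker f$, and $G$ is the
stabilizer of $f$ in $\SO(W)$. The scheme $J(V)$ is the zero scheme of $f$ on $J(W)$. Its complement is
$\Gm\times\{q=0,\ f=1\}=\Gm\times Q_{2m}$, the first coordinate being $f$.
It remains to apply Lemmas~\ref{sphere} and~\ref{formal}(4) again.
\end{proof}

\begin{lem}\label{cancel}
Let $N$ be an equivariant nondegenerate quadratic bundle of rank at least $2$ on a tame scheme, and let $G$ act
trivially on $\Hy$. If $N$ is a tame bundle and $J(N\perp\Hy)$ is tame, then $J(N)$ is tame.
\end{lem}

\begin{proof}
Write $J=J(N\perp\Hy)=\{(v,x,y)\ne0\mid q(v)+xy=0\}$, and let $Z$ be the closed subscheme $\{v=0,\ x=0\}$.
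The open subscheme $\{y\ne0\}$ of $J$ is isomorphic to $N\times\Gm$ and contains $Z$ as the zero section.
By Zariski excision the pair $(J,J\sm Z)$ gives the same modules as $(N\times\Gm,N^\times\times\Gm)$,
so it is tame. Hence $J\sm Z$ is tame.

The zero scheme of the invariant function $x$ on $J\sm Z$ is $J(N)\times\A^1$, and its complement is the
tame scheme $N\times\Gm$. Now use Lemma~\ref{formal}(4),(2).
\end{proof}

\begin{lem}\label{Gtame}
The scheme $G$ with the action by left translations is tame.
\end{lem}

\begin{proof}
Let $V$ be the natural module. For $G=\GL_n$ we have $G=\Fr_n(V)$, and Lemma~\ref{linear} applies.

In the symplectic and orthogonal cases put $m=\lfloor\opn{rk}V/2\rfloor$. Let $Y_k$ be the scheme of sequences
$(e_1,f_1),\dots,(e_k,f_k)$ of mutually orthogonal hyperbolic pairs in $V$. Over $Y_k$ there is an equivariant
decomposition
\begin{equation}\label{split}
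Y_k\times V=V_k\perp\Hy^k,
\end{equation}
where $\Hy$ is the symplectic or the quadratic hyperbolic plane with trivial action.
By Lemma~\ref{bundles} all the bundles $V_k\perp\Hy^i$ are tame. We prove by induction that $Y_k$ is tame for $k\le m$.
The scheme $Y_0$ is a point. Suppose that $Y_k$ is tame and $k<m$.

If $G=\Sp_{2m}$, forgetting $f_{k+1}$ gives an affine fibration $Y_{k+1}\to V_k^\times$.
So $Y_{k+1}$ is tame. At the end we get $Y_m=G$.

If $G=\SO_n$, the scheme $J(Y_k\times V)=Y_k\times J(V)$ is tame by Lemma~\ref{cone}. By~\eqref{split} and
$k$ applications of Lemma~\ref{cancel}, $J(V_k)$ is tame. The morphism $Y_{k+1}\to J(V_k)$ that forgets
$f_{k+1}$ is an affine fibration. Indeed, by nondegeneracy $e=e_{k+1}$ has, Zariski locally, an isotropic partner
$f\in V_k$ with $b(e,f)=1$. All such partners are uniquely written as $f+u-q(u)e$, where $u\in V_k$ is orthogonal to
$e$ and $f$. Thus $Y_{k+1}$ is tame. If $n=2m$, then $Y_m=\opn O_n$, and $G$ is open and closed in it.
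If $n=2m+1$, then $Y_m=G$: the complement of $m$ hyperbolic pairs has a unique generator completing them to a
basis of determinant $1$, and comparison of half-discriminants shows that $q$ takes the value $1$ on it.

Finally, let $G=G_2$ be the automorphism group scheme of the split octonions $\mathbb O$. It is known that
$G/\SL_3\cong Q_6$ over $\Z$, see~\cite[\S2.3]{AHWoct}. So $G/\SL_3$ is tame by Lemma~\ref{sphere}.
Let $N$ be the equivariant bundle on $G/\SL_3$ associated with the natural module of $\SL_3$.
The description of $\mathbb O$ by Zorn matrices gives an equivariant isomorphism
$$
(G/\SL_3)\times\mathbb O\cong(N\oplus\cO)\oplus(N\oplus\cO)^*,
$$
which takes the norm to the canonical pairing. Let $Q\subset\mathbb O$ be the scheme of elements of norm $1$.
It is isomorphic to $Q_7$, hence tame. If $Y$ is a tame scheme over $G/\SL_3$, then $Y\times Q$ is tame and is an
affine fibration over the pullback of $(N\oplus\cO)^\times$. Therefore, $N\oplus\cO$ and $N$ are tame
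bundles. Since $\SL_3$ acts simply transitively on $\Fr_2(\Z^3)$, we have $G=\Fr_2(N)$, and
Lemma~\ref{linear} applies.
\end{proof}

\begin{lem}\label{stable}
There exists $r$ such that $\Sigma^\infty\theta_r=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{Gtame} there is $r$ such that $I_X^r$ annihilates $F(X;G)$ for all $X$ and $F$.
Take $X=P^r\times G$, and let $z\in G(X)$ be given by~\eqref{theta} with $j=r$.
The innermost commutator $[[a_r,b_r],g]$ lies in $G(X)'$, so $z\in\gamma_r(G(X)')$ and $z-1\in I_X^r$.
Thus $z$ acts trivially on $F(X;G)$.

Apply this to $F=\Sigma^\infty G$ and to the class of the projection $(x,h)\mapsto h$. We see that the morphisms
$(x,h)\mapsto z(x)h$ and $(x,h)\mapsto h$ are stably equal. Restriction to $h=1$ shows that
$z:\Sigma^\infty X_+\to\Sigma^\infty G$ is zero. But $z$ is the composition of $\theta_r$ with the projection
$X_+\to P^{\wedge r}\wedge G$. This projection is stably a split epimorphism, because
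$\Sigma^\infty D_+\cong\mathbf 1\oplus\Sigma^\infty D$ for every pointed scheme $D$.
\end{proof}

\section{Proof of the nilpotent structure theorem}

For an ideal $\mf a$ of $R$ let $G(R,\mf a)$ be the kernel of $G(R)\to G(R/\mf a)$, and let $C(R,\mf a)$ be
the preimage of the centre. The subgroup $E(R,\mf a)$ is generated by the $E(R)$-conjugates of root unipotents
with parameters in $\mf a$. It is normal in $G(R)$, and
\begin{equation}\label{standard}
[E(R),G(R,\mf a)]\le E(R,\mf a);
\end{equation}
see~\cite{Vaserstein,StepUniloc}.

\begin{thm}\label{main}
Let $G$ be $\GL_n$ with $n\ge3$, the split group $\SO_n$ with $n\ge5$, or a simply connected
Chevalley--Demazure group scheme whose root system is irreducible of rank at least $2$ and has type
$A_l$, $B_l$, $C_l$, $D_l$ or $G_2$. There exists $c=c(G)$ such that for every commutative ring $R$ and every
ideal $\mf a$ of $R$
$$
\gamma_{c+1}\bigl(G(R)'\bigr)\le E(R)\qquad\text{and}\qquad
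\gamma_{c+2}\bigl(C(R,\mf a)'\bigr)\le E(R,\mf a).
$$
In particular, the groups $K_1^G(R)$ and $C(R,\mf a)/E(R,\mf a)$ are nilpotent-by-abelian.
\end{thm}

\begin{proof}
If $G$ satisfies Condition~\ref{list}, the first inclusion follows from Lemmas~\ref{stable} and~\ref{reduction}.
The homomorphism $\tG(R)\to G(R)$ is surjective on elementary subgroups. Its kernel lies in the split maximal
torus of $\tG$, and so consists of elementary elements. Hence $K_1^{\tG}(R)$ embeds in $K_1^G(R)$, which gives the
first inclusion in the remaining cases.

We have $C(R,\mf a)'\le G(R,\mf a)$. Therefore, by the first inclusion and~\eqref{standard},
$$
\gamma_{c+2}\bigl(C(R,\mf a)'\bigr)\le\bigl[\gamma_{c+1}\bigl(G(R)'\bigr),G(R,\mf a)\bigr]\le E(R,\mf a).\qedhere
$$
\end{proof}

Define the derived words by $\delta_0=x$ and $\delta_{d+1}=[\delta_d,\delta_d]$, where the two copies of
$\delta_d$ have disjoint variables. The next corollary allows any weight lattice.

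\begin{cor}\label{derived}
Let $G$ be $\GL_n$, $n\ge3$, or any Chevalley--Demazure group scheme with a root system as in
Theorem~\ref{main}. There exist $d$ and $L$ such that, for every commutative ring $R$, each value of $\delta_d$ in
$G(R)$ is a product of at most $L$ elementary root unipotents. Moreover,
$$G(R)^{(d)}=E(R),$$
unless the root system is $B_2=C_2$ or $G_2$ and $R$ has a residue field of two elements.
Apart from this exception, $E(R)$ is the largest perfect subgroup of $G(R)$.
\end{cor}

\begin{proof}
The commutator morphism lifts to $\tG$, so $K_1^G(R)'$ lies in the image of $K_1^{\tG}(R)$.
By Theorem~\ref{main} there is $d$ such that $G(R)^{(d)}\le E(R)$ for all $R$. In particular, the value of
$\delta_d$ at the generic elements is a product of some number $L$ of root unipotents. This factorization specializes
to any ring. Outside the exceptional cases $E(R)$ is perfect~\cite[Corollary~4.4]{Stein}, whence the
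remaining assertions.
\end{proof}

\begin{cor}
Let $G$ be a simply connected group from Theorem~\ref{main}. For the types $B_l$ and $C_l$ assume that $2$ is
invertible in $R$. For $G_2$ assume that $3$ is invertible and that no residue field of $R$ has two elements.
Then every subgroup $H\le G(R)$ normalized by $E(R)$ is an extension of a normal subgroup $E(R,\mf a)$ with
quotient whose commutator subgroup is nilpotent of class at most $c(G)+1$.
If $H$ is perfect, then $H=E(R,\mf a)$.
\end{cor}

\begin{proof}
Under these assumptions $E(R,\mf a)\le H\le C(R,\mf a)$ for some ideal $\mf a$, by the normal structure
theorem~\cite{StepNew}. Apply Theorem~\ref{main}.
\end{proof}

The abelian quotient in Theorem~\ref{main} cannot be omitted, even for simply connected groups.
As in~\cite{vdK,Bak}, examples come from topology.

\begin{prop}
Let $G$ be $\SL_n$ $(n\ge3)$, $\Spin_n$ $(n\ge7)$ or $G_2$. Then $K_1^G(R)$ is not nilpotent for some
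commutative ring $R$.
\end{prop}

\begin{proof}
Put $\mathbb K=\mathbb R$ in the first case and $\mathbb K=\mathbb C$ in the others. A maximal compact subgroup
$M$ of $G(\mathbb K)$ is connected and has 2-torsion in its integral homology. By Rao's theorem~\cite{Rao}, for such a group
none of the iterated commutator maps $M^k\to M$ is null-homotopic. Let $R_k$ be the ring of continuous
functions $M^k\to\mathbb K$. Elements of $E(R_k)$ are null-homotopic as maps to $G(\mathbb K)$, which
retracts onto $M$. Hence $\gamma_k(K_1^G(R_k))\ne1$, and we can take $R=\prod_kR_k$.
\end{proof}

We do not know whether Theorem~\ref{main} holds for $F_4$, $E_6$, $E_7$ and $E_8$. The proof of
Lemma~\ref{reduction} is valid for every simply connected group of rank at least 2, so only Lemma~\ref{stable} is
missing. For these types the generic elements and known results give the following weaker uniform statement.

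\begin{prop}\label{Engel}
Let $G$ be a simply connected Chevalley--Demazure group scheme with an irreducible root system of rank at least
$2$. There exist $c$ and $e\ge1$ such that $\gamma_{c+1}(K_1^G(R))$ has exponent dividing $e$ for every
commutative ring $R$.
\end{prop}

\begin{proof}
The rings $\Z[G^k]$ are Noetherian of finite dimension, so the groups $K_1^G(\Z[G^k])$ are nilpotent by~\cite{HV}.
Any $k$ elements of $K_1^G(R)$ lie in a homomorphic image of this group. Thus $K_1^G(R)$ is locally nilpotent, and the
case $k=2$ shows that it is $s$-Engel with $s$ independent of $R$. By a theorem of Burns and
Medvedev~\cite{BM}, there are $c$ and $e$ depending only on $s$ such that $\gamma_{c+1}$ of any finitely generated
nilpotent $s$-Engel group has exponent dividing $e$. Apply it to the finitely generated subgroups of $K_1^G(R)$.
\end{proof}

\end{document}
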